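\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\hcal}{\mathcal H}
\newcommand{\kcal}{\mathcal K}
\newcommand{\lcal}{\mathcal L}
\newcommand{\rcal}{\mathcal R}
\newcommand{\scal}{\mathcal S}
\newcommand{\wcal}{\mathcal W}
\newcommand{\gcal}{\mathcal G}
\newcommand{\bk}{\mathbf k}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defn}[theo]{{\sc Definition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\title[Eigenfunction bounds]{Optimal pointwise bounds for eigenfunctions of almost every smooth negatively curved metric}
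\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\ge2$. We consider conformal deformations $g=e^{2f}g_0$, where $f$ is a Gaussian random function in $C^\infty(M)$ which does not depend on the frequency. Our main result, Theorem \ref{main}, is that almost surely, if $g$ is negatively curved, all of its $L^2$-normalized eigenfunctions satisfy
$$\|\phi_\lambda\|_{L^\infty}=O_\epsilon(\lambda^\epsilon)\qquad\text{for every }\epsilon>0.$$
This is the bound of Sarnak's conjecture. It follows that the bound holds on a $C^\infty$-dense set of negatively curved metrics in every dimension, including dimension three, where it has arithmetic counterexamples. Restriction bounds for all submanifolds follow in Theorem \ref{restriction}.
\end{abstract}

\section{Introduction}
\subsection{Background}
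Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$, and let $(\phi_j)$ be an orthonormal basis with $-\Delta_g\phi_j=\lambda_j^2\phi_j$. The estimate $\|\phi_j\|_\infty=O(\lambda_j^{(n-1)/2})$ of Avakumovi\'c, Levitan and H\"ormander \cite{Ho} is attained on the round sphere. Sogge and Zelditch \cite{SZ} replaced $O$ by $o$ for generic metrics. In negative curvature, B\'erard \cite{Be} gained a factor $(\log\lambda_j)^{-1/2}$. The logarithm is the length of time for which the wave group is understood, whereas it takes time $\lambda^{n-1}$ to separate neighboring eigenvalues.

Berry's random wave model \cite{Ber} predicts much more, and Sarnak \cite{Sa} conjectured the bound $O_\epsilon(\lambda^\epsilon)$ on negatively curved surfaces. For Hecke eigenfunctions on arithmetic surfaces, Iwaniec and Sarnak \cite{IS} obtained $O(\lambda^{5/12+\epsilon})$. Rudnick and Sarnak \cite{RS} found arithmetic three-manifolds whose eigenfunctions grow polynomially, so in higher dimensions one can only ask for a generic statement.

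Deformations were brought to this problem by Eswarathasan and Toth \cite{ET}. They propagated an eigenfunction by a family of magnetic Schr\"odinger operators and showed that its mean square over the family is bounded at each point; metric deformations were treated in \cite{CJT}. Ingremeau and Vogel \cite{IV} obtained a polynomial gain in the sup norm for a random unitary conjugate of the Laplacian. In these works the functions estimated are not eigenfunctions of a Laplacian, and the operator depends on the frequency. Spectral statistics of randomly perturbed operators have been analyzed up to logarithmic times by Moy \cite{Mo}, and Kim and Tao \cite{KT} proved polynomial gains on random covers at bounded frequency. We know of no published polynomial gain for a fixed negatively curved metric outside the arithmetic setting.

\subsection{Discussion of Results}
Fix a smooth metric $g_0$ and a real orthonormal basis with $-\Delta_{g_0}e_j=\mu_j^2e_j$.

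\begin{defn}\label{model}
Given $a>0$ and a nondecreasing function $s(\mu)$, the random conformal deformation of $g_0$ is
$$g=e^{2f}g_0,\qquad f=a\sum_j\xi_j(1+\mu_j)^{-s(\mu_j)}e_j,$$
where the $\xi_j$ are independent standard Gaussians.
\end{defn}

If $s(\mu)\to\infty$, then $f$ is almost surely smooth, and its law has full support in $C^\infty(M)$. If $g_0$ is negatively curved, so is $g$ with probability tending to one as $a\to0$.

\begin{theo}\label{main}
There are $s_0=s_0(n)$ and a function $s_\infty(\mu)\uparrow\infty$, depending on $g_0$, with the following property. Let $s=s_\infty$, or let $s$ be a constant integer $\ge s_0$. Almost surely, if $g$ is negatively curved, then for every $\epsilon>0$ and all $\lambda\ge1$,
$$\sup_{x\in M}\ \sum_{|\lambda_j-\lambda|\le\lambda^{1-n}}|\phi_j(x)|^2\le C(g,\epsilon)\lambda^\epsilon .$$
In particular, every normalized eigenfunction of frequency $\lambda$ is $O_\epsilon(\lambda^\epsilon)$, and multiplicities are $O_\epsilon(\lambda^\epsilon)$.
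\end{theo}

The window $\lambda^{1-n}$ is the mean level spacing, so by Weyl's law the estimate is optimal up to $\lambda^\epsilon$.

\begin{rem}
An event is \emph{overwhelming} if its complement has probability $O(\lambda^{-\infty})$. We write $X\prec Y$ if $|X|\le\lambda^\epsilon Y$ is overwhelming for each $\epsilon>0$. Such bounds are made uniform in continuous parameters by using nets of polynomial size. We write $(\cdot,\cdot)$ for inner products and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. In polynomial dimension, the noncommutative Khintchine inequality (see \cite{Tr}) gives $\|\sum\xi_kB_k\|\prec\|\sum B_k^*B_k+B_kB_k^*\|^{1/2}$.
\end{rem}

\begin{theo}\label{restriction}
Every negatively curved metric on $M$ is a $C^\infty$ limit of conformal metrics whose eigenfunctions satisfy $\|\phi_j\|_{L^p(\Sigma)}=O_{\epsilon,\Sigma}(\lambda_j^\epsilon)$ for all compact submanifolds $\Sigma\subset M$ and all $p\le\infty$.
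\end{theo}

This follows from Theorem \ref{main} and the full support of $f$. It may be compared with the universal bounds of \cite{BGT}, and with \cite[Theorem 1.3]{ET}, where $\Sigma$ is fixed and the good deformations change with the frequency.

The difficulty is that a smooth metric has only $\lambda^{o(1)}$ Fourier modes large enough to affect a wave of frequency $\lambda$, while a unit window contains about $\lambda^{n-1}$ eigenfunctions. Section \ref{motivation} explains how these few parameters are used. Section \ref{micro} contains the microlocal background, Section \ref{mixing} treats logarithmic times, and Section \ref{poly} reaches times $\lambda^\delta$. Section \ref{renorm} passes from there to the level spacing, and Section \ref{proof} proves Theorem \ref{main}.

Several of our tools come from earlier work. Long-time WKB estimates of the kind used here are due to Anantharaman \cite{An}, and the counting argument in Section \ref{mixing} to Margulis \cite{Ma}. Section \ref{renorm} adapts the method of characteristics \cite{vSW,CEH} and the gain from traceless observables \cite{CES}. Its hypotheses are relatives of quantum expansion \cite{Ha} and of the alignment parameter \cite{Tr,BBvH}. Bounding random operators by rearrangements of a tensor is familiar from \cite{BLNvH}.

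\begin{rem}
The theorem says nothing about any particular metric, and so it does not settle Sarnak's conjecture in constant curvature. The function $s_\infty$ is not explicit.
\end{rem}

\section{Motivation: Propagators with random phases}\label{motivation}
Let $P_1,\dots,P_N$ be orthogonal projections with sum $1$, and let $U=\sum z_kP_kU_0$, where $U_0$ is unitary and the $z_k$ are independent and uniform on the circle. Let $F_k$ be $U^t$ with $P_k$ inserted at one fixed step. Every monomial of $F_k$ is divisible by $z_k$, and a monomial of degree $t$ involves at most $t$ variables. Hence
$$\E\|U^tv\|^2\le t\sum_k\E\|F_kv\|^2,$$
and the same holds with a fixed operator applied at the end. Thus the phases record the path, much as queries are recorded in \cite{Zh}, and we may measure the position at the cost of a factor $t$. For a chaotic flow, boundedly many well-spaced measurements erase the initial state. This controls the evolution up to a small power of $N$.

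By that time the perturbing potentials, compressed to a narrow energy window, are nearly free of one another. A further weak perturbation by the \emph{same} potentials then acts like a GOE matrix. We show that this property reproduces itself in narrower and narrower windows.

\section{Semiclassical background}\label{micro}
\subsection{Random potentials}
Let $\gcal_m$ be the set of metrics $g_*$ such that $g_*$ and $g_*^{-1}$ have $C^{10}$ norm at most $m$, the curvature is at most $-1/m$, and the geodesic flow $G^t$ satisfies, for normalized Liouville measure,
\begin{equation}\label{liverani}
\Big|\int F\cdot F'\circ G^t-\int F\int F'\Big|\le me^{-t/m}\|F\|_{\rm Lip}\|F'\|_{\rm Lip}.
\end{equation}
By Liverani's theorem on exponential mixing of contact Anosov flows \cite{Li}, each negatively curved $C^{10}$ metric lies in some $\gcal_m$.

Fix a small $\beta=\beta(n)>0$. Until Section \ref{proof}, $g$ is a smooth metric, possibly depending on $\lambda$, with $|\partial^jg|\le C_j\lambda^{\beta j}$ and within $\lambda^{-10n}$ in $C^{10}$ of some $g_*\in\gcal_m$. Put
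$$H_0=\frac{-\Delta_g-\lambda^2}{2\lambda},\qquad \nu=\frac{\vol(S^*M)}{(2\pi)^n}\lambda^{n-1},\qquad W=\lambda^{10\beta},\qquad r=\lambda^{-\alpha},$$
where $0<\alpha\le\beta/(10n)$. All operators are compressed to the range $\hcal$ of $1(|H_0|\le W)$, so that $\dim\hcal\le\lambda^n$. We write $\langle B\rangle=\nu^{-1}\tr B$.

Divide $M$ into $N\asymp r^{-2n}$ cells of diameter $O(r^2)$ and volume $v_k\asymp r^{2n}$, with centers $x_k$. Let $\chi\ge0$ be smooth, supported in $[0,\frac12)$ and constant near $0$. Using the exponential map of $g_0$, set
$$A_k(x)=v_k^{1/2}r^{-(n+1)/2}\chi\big(|\exp_{x_k}^{-1}x|_{g(x_k)}/r\big),\qquad \scal(B)=\sum_kA_kBA_k .$$
We normalize $\chi$ so that, for an even bump function $c$ with $\int_\R c=2\pi$,
\begin{equation}\label{cov}
\sum_kA_k(x)A_k(x')=r^{-1}c(\dist(x,x')/r)+O\big(1_{\dist(x,x')\le2r}\big).
\end{equation}
There are $b_k\asymp v_k^{1/2}r^{(1-n)/2}$ with $\sum b_kA_k=1+O(r)$. By (\ref{cov}), $\|\sum c_kA_k\|_{L^2}^2\lesssim r^{n-1}\sum|c_k|^2$.

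\begin{theo}\label{locallaw}
Let $V_0$ be real with $|\partial^jV_0|\le C_j\lambda^{\beta(j+1)}$, and let $H'=H_0+V_0+r^{-n-1}\sum\xi_kA_k$. For $0<\epsilon<\frac12$ and $\eta_*=\lambda^{1-n+\epsilon}$,
$$\sup_x\Im(H'-i\eta_*)^{-1}(x,x)\prec\lambda^{n-1},$$
uniformly in $g$ and $V_0$.
\end{theo}

The point is that $\alpha$ may be arbitrarily small. Through Section \ref{poly} we work with $H=H_0+V$, where $V=V_0+\sum u_kA_k$ and the $u_k$ are independent centered Gaussians of variance $\Gamma\in[r^{-2n-2}-1,r^{-2n-2}]$. The remaining variance is spent in Section \ref{renorm}.

\subsection{Local calculus}
Let $U(t)=e^{-itH}$ and $U_0(t)=e^{-itH_0}$. Let $\Pi$ be a smooth function of $H_0/W$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. The size and the frequencies of $V$ are at most $\lambda^{2\beta}$, so for $|t|\le\lambda^\beta$ the operator $U(t)\Pi$ does not feel the compression, modulo $O(\lambda^{-\infty})$. Through Section \ref{poly}, operators are tacitly composed with $\Pi$. The omitted part of a resolvent is $O(1/W)$, which beats the powers of $r$ that multiply it.

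We use the standard calculus \cite{Zw} for symbols losing $\lambda^{C\beta}$ per derivative. For bounded $t$,
\begin{equation}\label{short}
U(t)=U_0(t)\,{\rm Op}\Big(e^{-i\int_0^tV\circ G^s\,ds}(1+\cdots)\Big),
\end{equation}
where successive terms are polynomial in $u$ and gain $\lambda^{-1+C\beta}$ each. Let $\ell_0$ be one twentieth of the minimum of $1$ and the injectivity radius. If $\hat F\in C_0^\infty(-2\ell_0,2\ell_0)$ and $|E|\le W/2$, the local Weyl law gives
\begin{equation}\label{weyl}
F(H-E)(x,x)=\frac{\nu}{\vol M}\Big(\int F+O(\lambda^{-1/2})\Big).
\end{equation}
By (\ref{cov}) and Egorov's theorem, for $|t|\le2\ell_0$,
\begin{equation}\label{local}
\scal(U(t))=r^{-1}c(t/r)U(t)+O(1_{|t|\le3r}+\lambda^{-1/2}).
\end{equation}
Put $\Xi=|H-E-i|^{-1}$. It is dominated by a sum of $O(\log\lambda)$ nonnegative functions of $H$ whose Fourier transforms are bounded and supported in $[-\ell_0,\ell_0]$, plus $O(1/W)$. Hence
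\begin{equation}\label{smoothing}
\|\scal(\Xi)\|\prec1 .
\end{equation}

\subsection{Probes and words}
Put $\Omega=r^{-1/(100n)}$ and $P_E=1(|H-E|\le\Omega)$. Let $t_*=c_*\log(1/r)$, with $c_*$ so small that all exponential growth over time $t_*+1$ is at most $r^{-1/100}$. A small constant $\ell\ll\ell_0$ will be fixed in Proposition \ref{twolegs}.

A \emph{probe} is a family
$$a_k=\int\theta(t)U_0(-t)A_kU_0(t)\,dt,\qquad {\rm supp}\,\theta\subset[-\ell,\ell],\quad|\theta^{(j)}|\lesssim\Omega^{j/2}.$$
It is \emph{standard} if $\theta=\theta_0$, a fixed nonnegative function with $\sum_j\theta_0(t-j\ell)=1$. The symbols satisfy $\sum_k|a_k(\rho)|^2\lesssim\|\theta\|_{L^2}^2$. Thus a probe is bounded both as a column $\hcal\to\hcal\otimes\mathbb C^N$, in which case we say that it \emph{creates} its label $k$, and as a row, in which case it \emph{annihilates} the label. Modulo $O(\lambda^{-1/2})$, probes at bounded times commute, and a probe changes the energy $H$ by at most $\Omega$. For two probes and $|\sigma|\le\ell_0$,
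\begin{equation}\label{pair}
\sum_ka_kU(\sigma)\tilde a_k=\mathfrak m(\sigma)U(\sigma)+O(r\Omega),
\end{equation}
where $\mathfrak m$ is $2\pi$ times the cross-correlation of the two weights.

A \emph{forward word} is a product of boundedly many probes and factors $U(t)$ with $t\ge0$. Its complex conjugate is a \emph{backward word}. Two probes with the same label, summed over that label, form a \emph{line}. A \emph{train} is a word with standard probes at the times $jt_*$ and $jt_*+\ell_0$, $j=0,1,\dots$.

Let $\bar a_k(\rho)=b_k$ if the geodesic through $\rho$ passes within $2r$ of $x_k$ during $[-2\ell,2\ell]$, and $\bar a_k(\rho)=0$ otherwise. Then $|a_k|\lesssim\bar a_k$ and $\sum\bar a_k^2\asymp1$. On the universal cover, let $\Theta(x,y)$ be the Jacobian of polar coordinates.

\begin{lem}\label{wkb}
Let $\wcal_\bk$ be a forward word of duration $t=O(\log\lambda)$ with labels $\bk=(k_j)$. Modulo $O(\lambda^{-\infty})$, the kernel of $\wcal_\bk U_0(1)\Pi$ is
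$$\lambda^{\frac{n-1}2}\sum_{\gamma\in\pi_1(M)}\big(\Theta^{-1/2}e^{i\lambda\dist}B_\bk\big)(x,\gamma y),$$
where
$$|\partial^jB_\bk|\lesssim\lambda^{C\beta j}\,W(1+W|\dist-t-1|)^{-10}\prod_i\bar a_{k_i}(\rho_i).$$
Here $\rho_i$ is the point of the geodesic whose distance from $x$ is the time remaining after the $i$-th probe. The leading term of $B_\bk$ is a fixed Schwartz profile in $W(\dist-t-1)$ times $We^{-i\int V}\prod a_{k_i}(\rho_i)$.
\end{lem}

\begin{proof}
Hadamard's parametrix gives this form for $U_0(1)\Pi$. On such amplitudes $H$ acts as $-i\partial_{\dist}+V$ plus $\lambda^{-1}$ times a second order operator, and a probe acts as its symbol plus lower order differential operators. We solve the transport equations to all orders, which does not enlarge supports. In negative curvature, the Dirichlet Green operator of the Jacobi equation is bounded on $L^\infty$ uniformly in the length. Hence each derivative of a geodesic or of $\log\Theta$ with respect to the endpoints costs at most $\lambda^{C\beta}$. The $j$-th term therefore gains $\lambda^{-j(1-C\beta)}$, and for large $j$ the remainder beats the volume growth.
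\end{proof}

We have $\iint\sum_\gamma\Theta^{-1}F\,dx\,dy=\iint F\,d\rho\,dt$ for functions $F$ of a geodesic segment. This suggests the \emph{classical law} of the labels: choose $\rho$ by Liouville measure, and then choose the label at time $s$ with probability proportional to $\bar a_k(G^s\rho)^2$, independently for different probes. We identify $k$ with $x_k$, and sets of labels with their $r$-neighborhoods.

\begin{lem}\label{geometry}
\begin{enumerate}
\item[(a)] Two trajectories for which $\prod\bar a_{k_i}\ne0$, for the same labels of a train, have lifts which stay within $\ell_0/10$ of each other. The probe times of one of them may be moved by up to $\ell_0/100$.
\item[(b)] For three consecutive probes of a train, any two labels confine the third to a set of volume $O(r^{1/2})$.
\item[(c)] At times separated by $C\log(1/r)$, the labels lie in given sets $S_i$ with probability $O(\prod\vol S_i)$. The trajectory meets $J$ given balls of radius $2r$ near such times with probability $O(r^{J(n-1)})$.
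\item[(d)] Given one label, another lies in $S$ with probability $O((\vol S)^{1/n})$. The probability of returning to within $\varsigma$ of the starting point during a unit time interval which avoids $(-\ell,\ell)$ is $O(\varsigma^{n-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Two geodesics which meet, up to $O(r)$, at two points about $\ell_0$ apart agree up to $O(r)$ and a small time shift. They remain $r^{0.9}$-close until the next pair of probes. This proves (a). In (b), two labels leave $O(r^{-1/100})$ geodesics, each determined up to $O(r^{0.99})$.

For (c) and (d), cut a sphere in the universal cover into pieces of bounded diameter. The function $\Theta$ has bounded distortion on each piece, and the flow-out of a piece for bounded time covers $M$ with bounded density. At time $C\log(1/r)$ earlier, the piece has diameter at most $r$, so in (c) we may condition successively. At short times the density is $O(\dist^{1-n})$, which accounts for the exponent $1/n$.
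\end{proof}

\begin{lem}\label{hs}
Let $\wcal$ be a forward word of duration $O(\log\lambda)$. If all its labels are created, and restricted to an event of classical probability $p$, then $\nu^{-1}\|\wcal P_E\|_2^2\prec\Omega^2p+\lambda^{-1}$. If instead it contains a line of length at least $5\ell$, the same holds with $p=r^{n-1}$.
\end{lem}

\begin{proof}
Majorize $P_E$ by a time average of $U(t)$ near $t=1$ with weight $O(\Omega)$. Lemma \ref{wkb} then writes the kernel as a sum over $\gamma$ of terms bounded by $\Omega\lambda^{(n-1)/2}\Theta^{-1/2}\prod\bar a_{k_i}$. Each term depends on $u$ through $e^{-i\int V}$ and polynomial factors.

Expand the $2q$-th moment of the kernel. Since $\Gamma$ is large, a product of terms $\gamma_1,\dots,\gamma_q$ with the conjugates of terms $\gamma'_1,\dots,\gamma_q'$ has mean $O(\lambda^{-\infty})$, unless each $\gamma_i'$ lies within $6r$ of $\bigcup\gamma_i$ wherever $V$ acts. In that case each unit segment of $\gamma_i'$ is tangent, up to $O(r\log\lambda)$, to one of $O(\log\lambda)$ given segments. A homotopy class is determined by boundedly many of its segments, spaced $t_*$ apart. So there are only $(\log\lambda)^{O(1)}$ choices for the $\gamma'_i$. Hence the squared kernel is $\prec$ the sum over $\gamma$ of the squared bounds. Now integrate in $x$ and $y$. A line contributes $\sum_k\bar a_k(\rho)\bar a_k(G^s\rho)$, which is bounded and has mean $O(r^{n-1})$ by Lemma \ref{geometry}(d).
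\end{proof}

\section{Mixing at logarithmic times}\label{mixing}
\begin{lem}\label{count}
Given $\tau'=O(\log\lambda)$, the following holds when $\tau''$ is a large multiple of $\log\lambda$. Let $p,p'$ be functions on the universal cover, with Lipschitz norm at most $1$, supported within distance $2$ of the spheres of radius $\tau'$ about $y$ and $z$. Let $c_\gamma$ be the geodesic from $y$ to $\gamma z$. Then
$$\sum_\gamma\frac{\int p(c_\gamma(t))\,p'(\gamma^{-1}c_\gamma(t+\tau''))\,dt}{\Theta(y,\gamma z)}=\frac{\int p\,\Theta(\cdot,y)^{-1}\int p'\,\Theta(\cdot,z)^{-1}}{\vol(S^*M)}+O(\lambda^{-9n}).$$
\end{lem}

\begin{proof}
Replacing $g$ by $g_*$, or moving $y$ and $z$ by $\lambda^{-10n}$, changes each $c_\gamma$ and each $\log\Theta$ by $O(\lambda^{-10n}\log^2\lambda)$, by the bound on the Green operator. The sum of the relevant weights $\Theta^{-1}$ is bounded. So we may use $g_*$ and average $y,z$ against bump functions at scale $\lambda^{-10n}$. The left side becomes an integral of correlations, at times $\ge\tau''$, of functions on $S^*M$ whose Lipschitz norms are bounded by a power of $\lambda$ independent of $\tau''$. Apply (\ref{liverani}).
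\end{proof}

\begin{prop}\label{ladder}
There is $\tau_1=O(\log\lambda)$, independent of $\ell$, with the following property. Let $\wcal$ be a train of duration $\tau_1$. Let $\tilde\wcal$ have probes at the same times, with arbitrary weights translated by at most $\ell_0/200$. Put
$$\lcal B=\sum_\bk\wcal_\bk B\tilde\wcal_\bk^*,\qquad\rcal B=\frac1{2\pi\nu}\int\mathfrak m(\sigma)\tr(U(\sigma)B)\,U(-\sigma)\,d\sigma,$$
where $\mathfrak m$ is the product of the multipliers (\ref{pair}). Then $\|(\lcal-\rcal)B\|\lesssim r\Omega\,\nu^{-1}\|B\|_1$.
\end{prop}

\begin{proof}
We must evaluate $I=\sum_\bk(\wcal_\bk v,v')\overline{(\tilde\wcal_\bk\tilde v,\tilde v')}$ for unit vectors. By a partition of unity, assume that $v$ is $U_0(1)\Pi$ applied to a function supported in a small ball about $y$, and that $v'$ is $U_0(-1)\Pi$ applied to one supported near $z$; likewise for $\tilde v,\tilde v'$. By Lemmas \ref{wkb} and \ref{geometry}(a), we may lift the balls of $\tilde v,\tilde v'$ near $y,z$, and keep only pairs of geodesics with the same deck transformation.

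Write $\wcal=\wcal_3\wcal_2\wcal_1$, with durations $\tau',\tau'',\tau'$. For $y'$ near $y$, the gradient of $\dist(x,y')-\dist(x,y)$ decays exponentially in $\dist(x,y)$, and by interpolation so do its higher derivatives. So if $\tau'$ is a large multiple of $\log\lambda$, then $\wcal_1v$ lifts to a single WKB state
$$e^{i\lambda\dist(x,y)}\Theta(x,y)^{-1/2}h(x),\qquad|\partial^jh|\lesssim\lambda^{n+C\beta j},$$
where $h$ is a vector indexed by the labels. Different sheets are orthogonal by Lemma \ref{geometry}(a). Therefore $\int|h|^2\Theta^{-1}\lesssim1$, and interpolation gives $\int|\partial^jh|^2\Theta^{-1}\lesssim\lambda^{C\beta j}$. Define $\tilde h$ in the same way, and put $p_\sigma(x)=(h(x),\tilde h(x_\sigma))e^{-i\int_x^{x_\sigma}V}$, where $x_\sigma$ is $x$ moved radially by $\sigma$. The same orthogonality and (\ref{pair}) give
$$\int p_\sigma\Theta^{-1}=(U(\sigma)\wcal_1v,\tilde\wcal_1\tilde v)+O(\lambda^{-1/2})=\mathfrak m_1(\sigma)(U(\sigma)v,\tilde v)+O(r\Omega).$$
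Here $\mathfrak m_i$ is the multiplier of $\wcal_i$. Define $h',\tilde h',p'_\sigma$ similarly from $\wcal_3^*v'$ and $\tilde\wcal_3^*\tilde v'$.

Propagate through $\wcal_2$, and apply stationary phase transversally to $c_\gamma$ in both matrix elements. The Hessian has determinant $\Theta(y,\gamma z)/(\Theta(y,x)\Theta(x,\gamma z))$. In the product, the phases $e^{i\lambda\dist}$ cancel, and so do the integrals of $V$ except for the end pieces included in $p_\sigma,p_\sigma'$. The leading term of $I$ is
$$\Big(\frac{2\pi}\lambda\Big)^{n-1}\!\int\mathfrak m_2(\sigma)\sum_\gamma\frac{\int p_\sigma(c_\gamma(t))\,\overline{p'_\sigma(\gamma^{-1}c_\gamma(t+\tau''))}\,dt}{\Theta(y,\gamma z)}\,d\sigma .$$
By Lemma \ref{count} this is the required matrix element of $\rcal$, up to $O(r\Omega/\nu)$.

The error from (\ref{pair}) in $\wcal_2$ is bounded by the same sum with $r\Omega|h||\tilde h||h'||\tilde h'|$. The lower order terms are bounded by such sums with $\lambda^{-j(1-C\beta)}$ times derivatives of total order at most $2j$. Lemma \ref{count} and the $L^2$ bounds above show that all of these are $O(r\Omega/\nu)$.
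\end{proof}

For an operator $Z$ defined on $\hcal\otimes\kcal$, where $\kcal$ is an auxiliary space, put
$$[Z]=\sup_E\nu^{-1}\|\tr_\hcal(P_EZ^*ZP_E)\|.$$

\begin{cor}\label{erase}
There is $\tau_2=K\tau_1$ such that a train $\wcal$ of duration $\tau_2$ which creates all its labels satisfies $\|Z\wcal\|^2\lesssim[Z]+\lambda^{-1/3}\|Z\|^2$, for every $Z$ not acting on these labels.
\end{cor}

\begin{proof}
Take $\tilde\wcal=\wcal$ in Proposition \ref{ladder}. At a cost $O(\lambda^{-1/2})$, we may assume that $\lcal$ changes the energy on each side by $O(\Omega)$. The same is true of $\rcal$, which moreover kills blocks whose two energies are far apart. Since $P_E$ has rank $O(\Omega\nu)$, the map $\mathcal E=\lcal-\rcal$ has norm $O(r\Omega^2)$ in every Schatten class on each pair of windows. Write
$$\lcal^K=\sum_{i+j=K-1}\lcal^i\rcal\mathcal E^j+\mathcal E^K,\qquad(r\Omega^2)^K\le\lambda^{-10n}.$$
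The Choi matrix of each term in the sum is $\nu^{-1}$ times an integral of tensor products of bounded operators. So on a window $\lcal^K$ is dominated, as a completely positive map, by $B\mapsto C\nu^{-1}\tr B$. This bounds the blocks of $(\lcal^{*K}\otimes{\rm id})(Z^*Z)$ near the diagonal by $C[Z]$. The other blocks come only from $\mathcal E^K$.
\end{proof}

\section{Polynomial times}\label{poly}
Let $T=\lambda^\delta\le\Omega^{1/10}$, where $\delta$ will be chosen last. A quantity is \emph{negligible} if it is $\prec T^C\lambda^{-c}$, with $c,C>0$ independent of $\delta$. An operator $Z$ is \emph{small} if $\|Z\|\lesssim1$ and $[Z]\prec r^{1/(10n)}$. The following are small.
\begin{enumerate}
\item[(S1)] A word whose first annihilated label was created outside the word. This follows from (\ref{weyl}) and the bound on $\|\sum c_kA_k\|_{L^2}$.
\item[(S2)] The operator $b_k^{-1}a_k$, for fixed $k$. Its symbol is bounded and is supported on geodesics through one ball of radius $r$.
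\item[(S3)] The words in Lemma \ref{hs}, if $p\le r^{1/(5n)}$.
\end{enumerate}
A small operator stays small when it is preceded by probes creating labels, or followed by a bounded operator.

\subsection{Recording the path}
Let $\psi_0(u)$ be the square root of the density of $u$. A vector in $L^2(du)$ is \emph{tame} if it is obtained from $\psi_0$ times a fixed vector by applying boundedly many words, of duration $O(T)$, and fixed matrices of polynomial size. Suppose that $F(u)$ is a sum of such products and that
$$|(F\Psi,\Psi')|\prec\kappa\|\Psi\|\|\Psi'\|+O(\lambda^{-\infty})\quad\text{for tame }\Psi,\Psi'.$$
Applying this repeatedly to $\E\tr(F^*F)^p$, for arbitrary fixed $p$, gives $\|F(u)\|\prec\kappa$. We call this the \emph{moment argument}.

Let $K_k=i\partial_{u_k}$. A geodesic segment defines a vector $\mu=(\int A_k)_k$ with nonnegative entries, and $|\mu|\lesssim1$ for a unit segment. By (\ref{short}), a unit step is a superposition of functions $e^{-i(u,\mu)}$ times polynomials, modulo any power of $\lambda^{-1}$. Such a function shifts the spectrum of $K$ by $\mu$. The values $|u|_\infty>\lambda^{\beta/2}$, and the part $|K|>r^{3/4}$ of $\psi_0$, have weight $O(e^{-1/r})$. This absorbs the factor $\lambda^{O(T)}$ arising from $O(T)$ steps. Hence, modulo $O(\lambda^{-\infty})$, on a tame vector $K$ lies within $r^{3/4}$ of a signed sum of $O(T)$ such $\mu$. In particular $|K|\lesssim T$.

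Put $R_k=r^{-1}\sum b_lK_l$, summed over $\dist(x_l,x_k)\le3r$. This measures the time spent near $x_k$, in units of $r$. A forward word never decreases $R_k$, and it increases $R_k$ by at least some $c>0$ if it contains an interior probe with label $k$. Let $\Phi_k=\Phi(R_k)$, where $\Phi$ is a Gevrey function equal to $0$ on $[-\frac c5,\frac c5]$ and to $1$ outside $[-\frac c4,\frac c4]$. Modulo $O(\lambda^{-\infty})$, on tame vectors and their images under the $\Phi_l$,
\begin{equation}\label{record}
\sum_kb_k^2\Phi_k^2\lesssim T,\qquad(1-\Phi_k)F_k(1-\Phi_k)=0,
\end{equation}
whenever $F_k$ is forward and contains such a probe. The operator $\Phi_k$ averages translations of $u$ which are much shorter than $\Gamma^{1/2}$. So these vectors, like their derivatives, have mass $O(\lambda^{-\infty})$ outside any overwhelming event.

\begin{prop}\label{oneleg}
There is $\tau=O(\log\lambda)$ with the following property. Let $Z_1,Z_2$ be built from fixed matrices and forward words, which may also act on $\kcal$. If $Z_1^*$ and $Z_2$ are small, then $Z_2U(t)Z_1$ is negligible for $\tau\le t\le4T$.
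\end{prop}

\begin{proof}
Insert a train of duration $6J\tau_2$ into $U(t)$, using $\sum b_ka_k=\ell+O(r)$ at each probe. By (\ref{record}), for each label we may replace $F_k$ by $\Phi_kF_k+F_k\Phi_k-\Phi_kF_k\Phi_k$. Call the label created, annihilated or \emph{frozen} in these three cases. Let $\mathcal M$ be the resulting train, in which a frozen probe is $b_k^{-1}a_k$ with $k$ fixed. By Cauchy--Schwarz, (\ref{record}) and the moment argument, it suffices to show that $Z_2\mathcal MZ_1$ is negligible.

Divide the train into blocks of duration $\tau_2$. Suppose that some block creates all its labels. What follows it is small, by (S1), (S2) or the hypothesis on $Z_2$, and Corollary \ref{erase} applies. If some block annihilates all its labels, take adjoints.

Otherwise, by Lemma \ref{geometry}(b), each block contains one of the following: a frozen probe; a created label confined by two annihilated labels; or an annihilated label confined by two created ones. We can choose $J$ nonadjacent blocks of the same kind. By Lemma \ref{geometry}(a), at most one $\gamma$ contributes to each entry in Lemma \ref{wkb}. So the squared entries of $\mathcal M$ are bounded by $\lambda^n$ times the joint classical law of the endpoints and labels, restricted to trajectories which meet the frozen balls.

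In the first case, $\|\mathcal M\|_2^2\lesssim\lambda^nr^{J(n-1)}$ by Lemma \ref{geometry}(c). In the second case, write the entries as $\mathcal M(\omega,\bk)$, where $\bk$ lists the annihilated labels and $\omega$ lists the endpoints and the created labels. Write $\omega\sim\bk$ if the $J$ constraints hold. Then
$$\sum_\omega\Big|\sum_\bk\mathcal M(\omega,\bk)c_\bk\Big|^2\le\sum_\bk|c_\bk|^2\sum_{\omega\sim\bk}\sum_{\bk'}|\mathcal M(\omega,\bk')|^2\lesssim\lambda^nr^{J/2}|c|^2,$$
again by Lemma \ref{geometry}(c). Hence $\|\mathcal M\|^2\lesssim\lambda^{2n}r^{J/2}$. The third case is symmetric. Take $J$ large.
\end{proof}

Call $Z$ \emph{stably small} if it is small, and remains so when annihilating probes are inserted into its evolutions.

\begin{cor}\label{outgoing}
Let $Z_1$ be forward with $Z_1^*$ stably small. Let it be followed by a forward word with at most $q$ probes, all creating their labels, and let $s\ge(q+4)\tau$. Each of the following changes makes the product negligible:
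\begin{enumerate}
\item[(a)] adding an annihilating probe at time $s$;
\item[(b)] adding a line of length at least $5\ell$ with one end at time $s$;
\item[(c)] restricting some labels, the last of which is created at time $s$, to an event whose classical probability is at most $r^{1/(5n)}$ whenever a proper initial segment of these labels, possibly empty, is held fixed.
\end{enumerate}
\end{cor}

\begin{proof}
Take the last probe-free interval of length $\tau$ before the last time involved. What follows it is small by (S1) or (S3). The adjoint of what precedes it is small by (S1) or by hypothesis. Apply Proposition \ref{oneleg} to this interval.
\end{proof}

\subsection{Backward evolutions}
Let $F$ contain a forward word, and let $F_k$ be $F$ with a standard probe inserted at time $s$. The commutator $[K_k,F_k]$ inserts $\pm A_k$ at all times. Split this integral using the translates of $\theta_0$. By (\ref{cov}), the pieces within $10\ell$ of $s$ give $2\pi\ell F+O(r)$. A weight which is cut off by the end of a word can be smoothed at scale $\Omega^{-1/2}$, with error $O(\Omega^{-1/4})$. Modulo negligible terms we obtain
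\begin{equation}\label{sd}
2\pi\ell F=\sum_k(K_kF_k-F_kK_k)+\sum\pm(\text{$F$ with a line from $s$ to another time}),
\end{equation}
with $O(T)$ terms in the last sum.

\begin{prop}\label{backward}
Let $Z_1$ be as in Corollary \ref{outgoing}. Let $Z_2$ be stably small, and built from a backward word of duration $O(\log\lambda)$ on $\hcal$ or on $\kcal$. Then $Z_2U(t)Z_1$ is negligible for $\tau_3\le t\le4T$, for some $\tau_3=O(\log\lambda)$.
\end{prop}

\begin{proof}
Choose $J$ so that, among any $J$ times in $Z_2$, three lie within $t_*$ of each other. Late in $U(t)$, reserve places for $J$ trains of duration $\tau_2$, separated by gaps $\tau$. Insert their probes in chronological order, using (\ref{sd}). By Corollary \ref{outgoing}(a),(b), each step leaves two kinds of terms. Either a factor $K_k$ appears on the far left, where it costs $O(T)$, or a line goes to $Z_2$. After a line we abandon the current train and begin the next.

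If a train is completed we stop, and the term is negligible by Corollary \ref{erase}, since $Z_2$ is stably small. Otherwise there are $J$ lines. By Lemma \ref{wkb} applied to $Z_2$, three of their labels lie within $2r$ of one geodesic segment of length $t_*+1$. Then either the first two are within $r^{1/10}$ of each other, or they confine the third to a set of volume $O(r^{1/2})$. Both events are covered by Corollary \ref{outgoing}(c). The moment argument finishes the proof.
\end{proof}

We identify $\hcal\otimes\hcal$ with matrices, so that $U(t)\otimes U(t')$ is $B\mapsto U(t)BU(t')$.

\begin{prop}\label{twolegs}
Let $Z$ be a fixed selfadjoint operator on $\hcal\otimes\hcal$ which is small in each factor. There is $\tau_4=O(\log\lambda)$ such that, for $\tau_4\le|t|\le T$ and $|t'|\le T$, the operator $Z(U(t)\otimes U(t'))Z$ equals $Z\Lambda$ up to a negligible error. Here $\Lambda$ maps unit vectors to matrices of the form
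$$\int_{|\sigma|\le3T}c(\sigma)U(\sigma)\,d\sigma,\qquad\int|c|\prec T^C\nu^{-1/2}.$$
\end{prop}

\begin{proof}
Assume $t>0$. If $t'\ge0$, Proposition \ref{oneleg} applies and $\Lambda=0$. Let $t'<0$. Reserve a place for a train of duration $\tau_2+t_*$ in the first factor, far from both ends. Let $q$ be its number of probes, and fix $\ell$ with $30q\ell\le\ell_0/200$. Insert the probes chronologically by (\ref{sd}).

The two factors commute, so we may let either act first, creating the labels of the lines between them. With the first factor acting first, Corollary \ref{outgoing} disposes of $F_kK_k$ and of the lines within that factor. With the second acting first, $F_k$ is a negligible column by Proposition \ref{oneleg}, which disposes of $K_kF_k$. So the probe at time $s_j$ is joined to some time $t_j$ of the second factor. By Proposition \ref{backward}, applied before the other probes are inserted, we may assume that $t_1\ge(q+4)\tau+2\tau_2$.

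Consider three consecutive probes, numbered $1,2,3$ for the moment, with $\max t_i\ge(q+4)\tau$. We claim that the term is negligible unless, with one choice of sign,
\begin{equation}\label{parallel}
|t_i-t_1\mp(s_i-s_1)|\le30\ell,\qquad i=2,3.
\end{equation}
The first factor vanishes unless the three labels lie near one geodesic, with spacing given by the $s_i$. We apply Corollary \ref{outgoing}(c) to this event in the second factor. If one or two labels are held fixed, its probability is $O(r^{1/(2n)})$ by Lemma \ref{geometry}(b),(d).

Suppose that none is held fixed. Any two labels leave $O(r^{-1/100})$ possible geodesics, each determined up to $O(r^{0.99})$. The probability that the remaining label is that close to one of them, at a point where the trajectory makes an angle above $r^{1/2}$ with it, is $O(r^{1/3})$. So we may assume that the trajectory is tangent to the geodesic, within $r^{1/2}$, at all three labels. It then passes within $r^{1/3}$ of the $i$-th label near time $t_1\pm(s_i-s_1)$, as well as near time $t_i$. If (\ref{parallel}) fails, this has probability $O(r^{1/3})$ by Lemma \ref{geometry}(d). The claim follows.

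By induction, (\ref{parallel}) holds along the whole train with a constant sign. If the $t_j$ decrease, let the second factor act up to the last probe's partner, then let the first factor act, and then the rest of the second. The first factor now contains a train of duration $\tau_2$ creating its labels, followed by an annihilation. This is negligible by Corollary \ref{erase}.

If the $t_j$ increase, the lines in the last $\tau_1$ of the train form a map $\lcal$ as in Proposition \ref{ladder}. As in Corollary \ref{erase}, it equals $\rcal+O(r\Omega^2)$ on $\hcal\otimes\hcal$. Only free evolution follows it. Finally, $\int|\mathfrak m(\sigma)\tr(U(\sigma)B)|\,d\sigma\lesssim\nu^{1/2}\|B\|_2$ by (\ref{weyl}) and Plancherel's theorem.
\end{proof}

\subsection{Regularity}
Let $z=E+i\eta$. Put $\varrho(y)=\pi$ for $0\le y\le1$, and $\varrho(y)=2\arctan(W/y)$ for $1<y\le4W$. Define
$$G_y=\big(H-E-iy-i\eta\varrho(y)/\pi\big)^{-1},\qquad G=G_0,\qquad w^2=\eta\int_0^{4W}\frac{\Im G_y}{\eta+y}\,dy .$$
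We will always have $\|H-z\|\le3W$ with overwhelming probability, and then $w^2\asymp\eta|G|$. Let $(\mathsf E_a)$ be the GOE family of real symmetric matrices, normalized by $\sum\mathsf E_aB\mathsf E_a=\langle B\rangle+B^T/\nu$. Put
$$Q=\sum A_k\otimes A_k,\qquad Q^\circ=Q-\sum\mathsf E_a\otimes\mathsf E_a .$$

\begin{defn}\label{regular}
A triple $(H,z,A)$ of real symmetric matrices and a spectral parameter is \emph{$\kappa$-regular} if (\ref{smoothing}) holds and the following have norm $\prec\kappa$. Here $e=(\eta G_y)^j$, where $j\ge1$ is any fixed integer and $j=1$ if $y>1$.
\begin{enumerate}
\item[(R1)] $\eta^{-1}\langle e\rangle-i\varrho(y)1_{j=1}$;
\item[(R2)] the matrix $\big(\eta^{-2}\langle w^2A_kw^2A_l\rangle\big)_{k,l}$;
\item[(R3)] $\eta^{-1}(w\otimes w)Q^\circ(w\otimes w)$;
\item[(R4)] the block matrix with $\eta^{-1}wA_keA_lw$ in row $l$ and column $k$;
\item[(R5)] $\eta^{-1}w(\scal(e)-\langle e\rangle)w$, for $y\le1$.
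\end{enumerate}
\end{defn}

In (R4) a label is created and a different one is then annihilated. From (R1), (R5) and (\ref{smoothing}) we get
\begin{equation}\label{column}
\langle w^2\rangle\prec\eta,\qquad\eta^{-1}w\scal(w^2)w\le O_\prec(1)w^2+O_\prec(\kappa).
\end{equation}

\begin{prop}\label{start}
If $\delta$ is small, $\eta=T^{-1/2}$ and $|E|\le1$, then $(H,E+i\eta,A)$ is $\eta^{1/3}$-regular.
\end{prop}

\begin{proof}
We take $\delta$ so small that all negligible errors below are $\prec\eta$. Let $\zeta$ be a smooth cutoff to $|H-E|\le T$. Then $\zeta A_k\zeta$ is $T^C$ times $\zeta a_k\zeta$ for a probe $a$. Let $Z_A$ be the average of the block matrix $(A_kA_l)$ under $U_0(t)$ over $|t|\le\ell_0$. Let $Z_Q$ be the same average of $Q$ in its first factor. Their symbols are bounded by (\ref{cov}), and by (\ref{weyl}) their square roots are small, in each factor for $Z_Q$. By Cauchy--Schwarz in time,
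\begin{equation}\label{dom}
\zeta(A_kA_l)\zeta\lesssim T^C(Z_A+\lambda^{-1/2}),\qquad(\zeta\otimes1)Q(\zeta\otimes1)\lesssim T^C(Z_Q+\lambda^{-1/2}).
\end{equation}

Let $B=\zeta U(\sigma)$ with $|\sigma|\le3T$. We first show that
\begin{equation}\label{traces}
\nu^{-1/2}\|w(\scal(B)-\langle B\rangle)w\|_2\quad\text{is negligible}.
\end{equation}
For $|\sigma|\le15\ell$ this follows from (\ref{weyl}) and (\ref{local}). For larger $|\sigma|$, both $\nu^{-1}\|Q^{1/2}B\|_2^2=\langle B^*\scal(B)\rangle$ and $\langle B\rangle$ are expressed through words $\sum a_kU(\sigma')a_k$ with $|\sigma'|\ge5\ell$. For $\langle B\rangle$ we use (\ref{pair}) at $\sigma=0$. Both are therefore negligible, by Lemma \ref{hs} or Proposition \ref{oneleg}. Since $\|(w\otimes w)Q^{1/2}\|\prec1$ by (\ref{smoothing}), this gives (\ref{traces}).

Now $e/\eta=\int_0^\infty k(t)U(t)\,dt$, where $|k|\lesssim e^{-\eta t/2}$ and $k$ has bounded derivatives away from $0$. Split it smoothly as $F_1+F_2+F_3$, with times in $[0,20\ell]$, $[10\ell,2\tau]$ and $[\tau,T]$. Then $|F_1|+|F_2|\prec\Xi$, and $F_2,F_3$ are unchanged by $\zeta$. We have just seen that $\langle F_2+F_3\rangle$ is negligible. So (R1) follows from (\ref{weyl}), together with Weyl's law for $|H|\ge W/4$. The matrix in (R2) is $O(T^Cr^{n-1})$.

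Similarly $w^2=w_s+w_l$, where $w_l$ involves times $|t|\ge\max(\tau,\tau_3,\tau_4)$ and $|w_s|\prec\eta\Xi$. Let $Y(F)$ denote either $\scal(F)$ or the block matrix $(A_kFA_l)$ of (R4), so that $\|Y(F)\|\le\|\scal(|F|)\|$. We treat the three parts in turn.

The operator $Y(F_3)$ is negligible, by (\ref{dom}) and Proposition \ref{oneleg}.

The operator $Y=\zeta Y(F_2)\zeta$ has norm $\prec1$, and it is an average of stably small words with weight $O(T^C)$. By Proposition \ref{backward}, its conjugate and its adjoint, $Yw_lY^*$ is negligible. Hence $\|Yw\|^2\prec\eta$. Removing the cutoffs costs $\|w(1-\zeta)\|\lesssim\eta^{1/2}$.

For $F_1$, (R5) follows from (\ref{local}). In (R4), commute $A_l$ past $U(-t)A_kU(t)$ and sum over $l$ by (\ref{local}). This gives $Y(F_1)^*Y(F_1)\lesssim Z_A+\lambda^{-1/3}$. Moreover $\|Z_A^{1/2}w\|^2\prec\eta$, by the same splitting of $w^2$ and Proposition \ref{oneleg}. This proves (R4) and (R5).

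Finally, let $Q_w=\eta^{-1}(w\otimes w)Q(w\otimes w)$. Its norm is $\prec1$ by (\ref{column}). In the middle of $Q_w^2$ stands $Q^{1/2}(w^2\otimes w^2)Q^{1/2}$. The term $w_s\otimes w_s$ contributes $O_\prec(\eta^2)$ to this, by (\ref{smoothing}). By (\ref{dom}) and Proposition \ref{twolegs}, the other terms are $Q^{1/2}\zeta\Lambda$ up to negligible errors. By (\ref{traces}), $(w\otimes w)Q\zeta\Lambda$ takes values in the span of $w^2$, up to negligible errors. So if $p$ projects onto this span, then $\|(1-p)Q_w\|^2\prec\eta$. Also $(Q_ww^2,w^2)=\eta^{-1}\tr(w^4\scal(w^4))$ equals $(\tr w^4)^2/(\nu\eta)$ with relative error $\prec\eta$, by (\ref{traces}) and (\ref{smoothing}). Thus $Q_w$ is within $O_\prec(\eta^{1/2})$ of the map $B\mapsto w^2\tr(w^2B)/(\nu\eta)$. This map is the GOE term, up to $O(1/(\nu\eta))$, which proves (R3).
\end{proof}

\section{Proof of Theorem \ref{locallaw}}\label{renorm}
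Let $\eta_0=T^{-1/2}$ and $\vartheta=1/(\nu\eta_*)$. Throughout this section $\eta_*\le\eta\le\eta_0$, and $\kappa$ is a negative power of $\lambda$ with $\kappa\ge\eta_0^{1/2}+\vartheta$.

\subsection{Diagrams}
A \emph{letter} is $\eta G_y$ or $\eta G_y^*$. It is \emph{far} if $y>1$, and \emph{near} otherwise. An \emph{edge} is either $\eta\Im G$, or a product of letters whose near letters are all starred or all unstarred. An edge is \emph{double} if it is not a single letter. Every edge is $O(w^2)$, a double edge is $O(w^4)$, and a double edge with a far letter is $O(\eta w^2)$. A product of $j$ unstarred near letters is an average of powers $(\eta G_y)^j$, so regularity applies to it.

A product of two edges is a combination of double edges with bounded coefficients. Indeed, for near letters the resolvent identity shortens a mixed product until two letters remain, and then
$$(2\eta+y+y')\,\eta^2G_yG_{y'}^*=y\,\eta^2G_yG+y'\eta^2G_{y'}^*G^*+2\eta^2\Im G .$$
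In this reduction we leave a far letter at either end in its place.

A \emph{loop} with $v\ge1$ vertices is $\eta^{-1-v/2}\langle e_1A_{k_1}\cdots e_vA_{k_v}\rangle$, where the $e_i$ are edges. An \emph{empty loop} is $\langle G_y\rangle-i\varrho(y)$, its conjugate, or $\eta^{-1}\langle e\rangle$ for an edge $e$ which is a product of at least two letters. A \emph{diagram} $D$ is $\vartheta^q$ times a product of loops, in which the vertices are paired by \emph{lines}. Each line now stands for the tensor $Q^\circ$. We require:
\begin{enumerate}
\item[(D1)] a loop with one vertex, or with just two vertices joined to each other, has a double edge;
\item[(D2)] if a line encloses only one far letter, then the letters on the outer sides of its ends are far.
\end{enumerate}
The \emph{weight} of $D$ is $|D|_*=3q+3\#\{\text{lines}\}+\#\{\text{empty loops}\}$.

\begin{lem}\label{diagram}
For a $\kappa$-regular triple, $D\prec\lambda^{-c|D|_*}$ for every diagram, where $c>0$ depends only on $n$ and $\log\kappa/\log\lambda$.
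\end{lem}

\begin{proof}
Each empty loop and each factor $\vartheta$ is $\prec\kappa$, so we need only gain from the lines. Regard the $i\mathsf E_a$ as further members of the family $A$. Share each edge between its two vertices, so that a vertex is $\eta^{-1/2}wA_kw$ between bounded functions of $H$. We use three facts.

(i) By (\ref{column}), a vertex has norm $\prec1$ and Hilbert--Schmidt norm $\prec(\nu\eta)^{1/2}$, as a row or a column. The same holds when it is contracted with a Gaussian vector. We use such vectors to represent the lines and free labels from which we seek no gain.

(ii) A creation immediately followed by an annihilation has norm $\prec\kappa^{1/2}$. This is (R4) or (R5), supplemented by (D2) and (\ref{smoothing}) for an enclosed far letter. If one of the labels in (R4) belongs to the GOE family, square the block matrix and sum over that label. The result is bounded by (R2) plus $O_\prec(\vartheta)$.

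(iii) If two strings of vertices are joined by $J$ lines, then by the Erd\H os--Szekeres theorem $\sqrt J$ of these occur in the same or in opposite order. All our basic matrices are symmetric, so after transposing one string (R3) gives a gain $\kappa^{\sqrt J}$ on $\hcal\otimes\hcal$.

First view a single loop as a tensor in the labels which leave it. Its Euclidean norm is $\prec\kappa^{1/4}$. If some label leaves, this follows from (R2), (i) and (D1). If none leaves, the loop contains a pair as in (ii), and we use H\"older's inequality with the Hilbert--Schmidt norms of the first and last vertices. If the pair includes one of these, it has trace norm $\prec\nu\eta$ and we interpolate. For a loop with two vertices, the double edge supplies the second Hilbert--Schmidt factor; if it contains a far letter, it supplies the gain as well.

Fix large integers $K\ll b$. Cut each loop with at least $b$ vertices into \emph{blocks} of $b$ to $2b$ vertices, by inserting bases of $\hcal$. This costs $\lambda^n$ per block. The blocks and the shorter loops are the \emph{nodes} of a tensor network. For any ordering of the nodes, the network is bounded by the product of their norms as operators from labels of earlier nodes to labels of later ones.

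Call a block \emph{heavy} if at least $b/K$ of its vertices are joined to a single node. If this is another node, then (iii) bounds the pair, merged into one node, by $\lambda^{-20nK}$ once $b$ is large. If it is the block itself, then either many lines pass over one point, where we cut again and use (iii), or many lines are disjoint, and we use (ii). The bound is the same. A node is heavily joined to at most $2K$ others. So a maximal disjoint family of these pairs and blocks has at least one member for every $4K+2$ heavy blocks.

After merging, a block which is not heavy is joined to at least $(K-1)/2$ other nodes. Choose one vertex for each, group these into consecutive pairs, and order the nodes at random. Each pair is a creation followed by an annihilation with probability $1/6$, and then (ii) applies somewhere between them. For some ordering we therefore gain, on average, $\kappa^{K/60}\le\lambda^{-2n}$ for each such block.

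Altogether we gain a fixed power of $\lambda$ per node, and there are at least $\#\{\text{lines}\}/b$ nodes.
\end{proof}

\subsection{One step with loss}
\begin{lem}\label{step}
There is an absolute constant $C_0$ with the following property. Let $(H,z,A)$ be $\kappa$-regular, and let $L$ be a positive power of $\lambda$ with $L^{2C_0}\kappa^{1/2}\le1$. Let $X=\sqrt t\sum\xi_kA_k$ be independent noise, and put $z'=z-i\pi t$. Assume that $\eta'=\Im z'\ge\eta/L$. Then $(H+X,z',A)$ is $L^{C_0}\kappa^{1/2}$-regular, and its resolvent satisfies $(v,|G'|v)\prec(v,|G|v)$ for each fixed $v$.
\end{lem}

\begin{proof}
By (\ref{smoothing}), $\|\Xi^{1/2}X\Xi^{1/2}\|\prec\eta^{1/2}$. So for far $y$ we have $G'_y-G_y=\Xi^{1/2}O_\prec(\eta^{1/2})\Xi^{1/2}$. This settles the far letters and preserves (\ref{smoothing}).

Let $y\le1$, and put $\tilde X=wXw/\eta$. We have $\|\tilde X\|\prec1$. By (\ref{column}), the compression of $\tilde X$ to $|H-E|\ge L\eta$ is $\prec(L^{-1}+\kappa)^{1/2}$. So that block of $w(H+X-z'-iy)w/\eta$ has a bounded inverse. On the complementary range we use $\|G'_y\|\le L/\eta$. Solving for the other blocks gives
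\begin{equation}\label{apriori}
\eta\|w^{-1}G_y'w^{-1}\|\prec L^C .
\end{equation}
Hence the new weight satisfies $w'^2\prec L^Cw^2$, and (R2), (R3) persist with a loss $L^C$.

By (\ref{apriori}), each derivative in $\xi$ of a product of weighted resolvents costs $L^C$. So such a product has Hermite degree at most $J/2$, modulo $O(\lambda^{-\infty})$, where $J=L^{C'}$ with $C'$ absolute. We work on polynomials of degree at most $J$. There $X=X_++X_-$, where $X_\pm$ raise and lower the degree. Write $M=G_y$, and let $\mathsf P$ project onto degree $J$. By the commutation relations, (R1), (R4) and (R5),
$$X_-MX_+=i\pi t(1-\mathsf P)+\eta\,w^{-1}O_\prec(J\kappa)w^{-1}.$$
Therefore, with the same error,
$$(1+X_-M)M^{-1}(1+MX_+)=H+X-z'-iy-i\pi t\mathsf P .$$
The right side has an inverse $\gcal$ which satisfies (\ref{apriori}), by the same argument with $J^2$ in place of $L$. It agrees with $G'_y$ on our products. The two outer factors on the left are unipotent, and hence
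\begin{equation}\label{normal}
\gcal=M-MX_+\gcal(1+X_-M)-\gcal X_-M+\eta^{-1}w\,O_\prec(L^C\kappa)\,w .
\end{equation}

Substitute (\ref{normal}) in (R4) and (R5). The second and third terms contain $A_kMX_+$ or $X_-MA_l$, and are $\prec L^C\kappa$ by (R4). Their traces are $\prec L^C\kappa^{1/2}$ by (R2). By (R3), the vectors $\eta^{-1/2}wA_kwv'$ have a Gram matrix of norm $\prec\kappa\|v'\|^2$. So the same two terms contribute $O_\prec(L^C\kappa^{1/2})(v,|G|v)$ to $(v,\gcal v)$. The moment argument turns these into bounds with overwhelming probability. This proves the case $j=1$ and, on integrating in $y$, the bound for $(v,|G'|v)$.

The argument is unchanged if $z$ and $z'$ are both moved by at most $\eta'\lambda^{-\epsilon'}$, for any $\epsilon'>0$, since $M$ is then given by a finite Taylor expansion in powers of $G_y$. Cauchy's formula gives the case $j\ge2$ with a loss $\lambda^{j\epsilon'}$, and $\epsilon'$ is arbitrary.
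\end{proof}

\subsection{Recovering the loss}
Let $\eta_j=\eta_0L^{-j}$, where $L$ is a small power of $\lambda$ chosen so that $\eta_{j_*}=\eta_*$ for a bounded integer $j_*$. Take $\Gamma=r^{-2n-2}-(\eta_0-\eta_*)/\pi$. Fix $|E_0|\le1$, and start from $\hat H_0=H-E_0$ and $A^{(-1)}=A$. With $G=(\hat H_j-i\eta_j)^{-1}$, define
\begin{equation}\label{center}
A_k^{(j)}=A_k^{(j-1)}-\pi^{-1}\langle\Im G\,A_k^{(j-1)}\rangle,\qquad\hat H_{j+1}=\hat H_j+\sqrt{t_j}\sum_k\xi^{(j)}_kA^{(j)}_k,
\end{equation}
where $\pi t_j=\eta_j-\eta_{j+1}$ and the $\xi^{(j)}$ are independent. Then $\hat H_{j_*}=H'-E_*$, with $H'$ as in Theorem \ref{locallaw} and $E_*$ a random scalar.

By Proposition \ref{start} and Lemma \ref{diagram}, all diagrams for $(\hat H_0,i\eta_0,A)$ are $\prec\lambda^{-c_1|D|_*}$. Put $\kappa_1=\lambda^{-c_1/10}$, decreasing $c_1$ so that $\kappa_1\ge\eta_0^{1/3}+\vartheta$. Let $c_2$ be the exponent of Lemma \ref{diagram} for $\kappa_1^{1/4}$. We choose $L$ with $L^{2C_0}\kappa_1^{1/2}\le1$ and $L^4\le\lambda^{\min(c_1,c_2)}$.

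\begin{prop}\label{induction}
Each triple $(\hat H_j,i\eta_j,A^{(j)})$ is $\kappa_1$-regular.
\end{prop}

\begin{proof}
Assume this for all earlier indices. By Lemmas \ref{step} and \ref{diagram}, all diagrams at intermediate times of the earlier steps are $\prec\lambda^{-c_2|D|_*}$. We claim that diagrams for the $j$-th triple satisfy
\begin{equation}\label{mean}
|\E D|\lesssim\lambda^{-c_1|D|_*/2}.
\end{equation}
We expand $\E D$ backward in time. A \emph{singleton} is a loop $\eta^{-3/2}\langle\eta\Im G\,A_k\rangle$.

Within a step, run the noise as a Brownian motion, with $\dot\eta=-\pi$. Then $\frac d{dt}\E D$ is computed by the heat equation. It inserts a new line $Q=Q^\circ+\sum\mathsf E_a\otimes\mathsf E_a$ in all possible ways, each end replacing a letter $G_y$ by $G_yA_kG_y$. It also differentiates the spectral parameters and the explicit powers of $\eta$. We obtain
\begin{equation}\label{ode}
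\frac d{dt}\E D=-\frac{\pi\,d(D)}\eta\,\E D+\frac1\eta\sum_{D'}c_{D'}(t)\,\E D',\qquad c_{D'}=O(1),
\end{equation}
where $d(D)$ is the number of letters minus the number of loops minus the number of lines. The terms $D'$ are as follows.
\begin{itemize}
\item The part $Q^\circ$ adds a line.
\item A GOE line between different loops merges them, with a factor $O(\vartheta^2)$.
\item A GOE line within a loop either reverses part of it, with a factor $O(\vartheta)$, or splits it in two.
\item A splitting within one edge creates an empty loop. If both ends lie in the same letter, the resulting $\langle G_y\rangle G_y^2$ combines with the derivative $-i\varrho(y)G_y^2$.
\end{itemize}
An operation destroys at most two empty loops. So each of these raises the weight, except for a splitting between different edges. That splitting increases the number of nonempty loops, and so can occur only boundedly often at a given weight. Conditions (D1) and (D2) are preserved: all newly joined edges are double, and a far letter next to a vertex stays there.

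Every loop contributes at least $0$ to $d(D)$, except a singleton, which contributes $-\frac12$. Thus iterating (\ref{ode}) over one step costs powers of $\log\lambda$, and at most $L^{1/2}$ for each singleton. An operation which affects a singleton raises the weight, and it affects at most two of them.

At the beginning of the step we substitute (\ref{center}). A vertex is either kept, or removed and placed in a new singleton. An existing singleton is multiplied by $1-\pi^{-1}\Im\langle G\rangle$, which is a combination of empty loops. The GOE part of a line is not recentered. This produces additional terms in which a GOE line merges a singleton with another loop, and these have larger weight. So the weight never decreases, and it rises by at least one for each existing singleton. Consequently, passing from weight $\mathsf w$ to weight $\mathsf w'$ costs $O_\prec(L^{\mathsf w'-\mathsf w})$ in total.

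Stop expanding a term when its weight $\mathsf w'$ exceeds a large constant. Allowing for its remaining singletons, it is $\prec L^{2\mathsf w'}\lambda^{-c_2\mathsf w'}$, which is smaller than any prescribed power of $\lambda$. All other terms reach $(\hat H_0,i\eta_0,A)$, and are $\prec L^{\mathsf w'-\mathsf w}\lambda^{-c_1\mathsf w'}$. Diagrams are always polynomially bounded, so the exceptional events do not matter. This proves (\ref{mean}).

Now take the $2p$-th Schatten moment of each quantity in Definition \ref{regular}. The weight $w^2$ is a combination of letters with total coefficient $O(\log\lambda)$. So each moment is at most $\lambda^{2n}$ times a combination of diagrams of weight at least $3p/2-3$, as we now check. For (R1), (R3) and (R5) this is immediate, the transposition term in (R5) being $O(\vartheta)$. In (R2) and (R4) the lines are $Q$, and we expand them as $Q^\circ$ plus GOE. In (R2), every GOE line but one merges two loops. In (R4) there are $\lfloor p/2\rfloor$ crossing pairs of lines in disjoint intervals. If both lines of a pair are GOE, then either the first reverses, or it splits and the second merges. So each pair contributes weight at least $3$.

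Since $p$ is arbitrary, (\ref{mean}) and Markov's inequality give (R1)--(R5) with $\kappa_1$. Finally (\ref{smoothing}) persists, because the vector subtracted in (\ref{center}) has length $\prec\eta_j^{1/2}$ by (R2).
\end{proof}

To finish the proof of Theorem \ref{locallaw}, let $v$ be the projection of $\delta_x$ to $\hcal$. By (\ref{weyl}), $(v,|\hat H_0-i\eta_0|^{-1}v)\prec\nu/\eta_0$. Applying Lemma \ref{step} at each of the $j_*$ steps gives
$$(v,|H'-E_*-i\eta_*|^{-1}v)\prec\nu/\eta_0 .$$
This holds simultaneously for $x$ and $E_0$ in nets of polynomial size. The map $E_0\mapsto E_*$ has a polynomially bounded Lipschitz constant, and $|E_*-E_0|\prec\eta_0^{1/2}$. So some point of the net has $|E_*|\le\eta_*$. Since $\eta_0^{-1}=\lambda^{\delta/2}$ and $\delta$ is arbitrarily small, the theorem follows. \qed

\section{Proof of Theorem \ref{main}}\label{proof}
We now write $g=e^{2f}g_0$ for the random metric, and put $\beta'=\beta/(10n)$.

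\begin{prop}\label{onefreq}
Fix an integer $s\ge s_0(n)$, and fix $m$ and $\epsilon$. Suppose that the Gaussian coefficients of $f$ with $\mu_j\le\lambda$ have standard deviations at least $m^{-1}(1+\mu_j)^{-s}$. Consider the event that $g\in\gcal_m$, that $\|g\|_{C^{s-2n}}\le\lambda^{\beta'}$, and that some normalized combination $\phi$ of eigenfunctions with $|\lambda_j-\lambda|\le2\lambda^{1-n}$ has $\|\phi\|_\infty>\lambda^\epsilon$. Its probability is at most $\lambda^{-n-2}$ for $\lambda\ge\lambda_0(s,m,\epsilon)$.
\end{prop}

\begin{proof}
Take $r=\lambda^{-1/(2s)}$ and $\|h\|_s=\|(1-r^2\Delta_{g_0})^{s/2}h\|_{L^2}$. Let $\mathsf Q$ project onto the span $\mathcal V$ of the $e_j$ with $\mu_j\le\lambda^{\beta'}$, and put $\varsigma=\lambda^{-1+\beta'}$. By hypothesis we can write $f=f'+f''$ with independent summands, where $f''$ is standard Gaussian on $\mathcal V$ for the norm $\varsigma^{-1}\|\cdot\|_s$. Condition on $f'$. The ball $\|f''\|_s\le\varsigma\lambda^{n\beta'}$ is overwhelming.

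If no point of this ball satisfies the first two conditions of the event, there is nothing to prove. Otherwise fix such a point $f''_*$, with metric $g_*$. Let $g_1$ be a mollification of $g_*$ at scale $\lambda^{-\beta'}$. For large $s_0$ it is within $\lambda^{-10n}$ of $g_*$ in $C^{n+10}$, and it satisfies the assumptions of Section \ref{micro}. We use $g_1$ to define $H_0$ and the $A_k$.

Write $g=e^{2h}g_*$, with $h=f''-f_*''$, and let $\psi=e^{(n-2)h/2}\phi$. By the conformal transformation law,
$$\big(H_0-\lambda(h+\mathcal N(h))\big)\psi=O(\lambda^{1-n})$$
in the semiclassical Sobolev space of order $n$, where
$$\mathcal N(h)=\frac{e^{2h}-1-2h}2-\frac{\Delta_{g_1}e^{(n-2)h/2}}{2\lambda^2e^{(n-2)h/2}} .$$
The norm $\|\cdot\|_s$ is an algebra norm up to a factor $O(r^{-n/2})$, and $\|g_1\|_{C^{s+2}}\lesssim\lambda^{\beta}$. So on our ball $\mathcal N$ is $\lambda^{-1/2}$-Lipschitz for $\|\cdot\|_s$. For large $s_0$, the tail $(1-\mathsf Q)\mathcal N(h)$ is $O(\lambda^{-10n})$ in $C^n$. We may therefore use the potential $V=-\lambda(h+\mathsf Q\mathcal N(h))$.

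Since $\dim\mathcal V\lesssim\lambda^{n\beta'}$, the map $f''\mapsto f''+\mathsf Q\mathcal N(h)$ is injective on the ball, and changes both the volume and the Gaussian density by a factor $1+o(1)$. Hence the law of $V$ on the ball is at most twice that of $V_0=-\lambda h$.

Let $\eta_*=\lambda^{1-n+\epsilon/2}$, and call a potential bad if $\Im(H_0+V-i\eta_*)^{-1}(x,x)>\lambda^{n-1+\epsilon/2}$ for some $x$. Put $\mathcal X=r^{-n-1}\sum\xi_kA_k$. With overwhelming probability, $(1-\mathsf Q)\mathcal X=O(\lambda^{-\infty})$ and $\|\mathcal X\|_s\le\lambda\varsigma$. By Theorem \ref{locallaw}, $V_0+\mathsf Q\mathcal X$ is bad with probability $O(\lambda^{-\infty})$. The shift $\mathsf Q\mathcal X$ has Cameron--Martin norm at most $1$ for the law of $V_0$. By Cauchy--Schwarz, $V_0$ is bad with probability $O(\lambda^{-\infty})$, and hence so is $V$.

Suppose that $V$ is not bad. By ellipticity, the component of $\psi$ orthogonal to $\hcal$ is $O(1)$ in $L^\infty$. Its component $\psi_1\in\hcal$ satisfies $\|(H_0+V-i\eta_*)\psi_1\|\lesssim\eta_*$. Therefore
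$$|\psi_1(x)|^2\lesssim\eta_*\Im(H_0+V-i\eta_*)^{-1}(x,x)\le\lambda^\epsilon,$$
and $\|\phi\|_\infty\le\lambda^\epsilon$ for large $\lambda$.
\end{proof}

For constant $s$, the metric is almost surely in $C^{s-2n}$, and if it is negatively curved it lies in some $\gcal_m$. Apply Proposition \ref{onefreq} along a sequence of frequencies with spacing $\lambda^{1-n}$. The probabilities are summable, so the Borel--Cantelli lemma bounds every normalized spectral cluster. By duality this is the estimate of Theorem \ref{main}.

For the smooth case, choose an integer-valued $s_\infty\ge s_0$ tending to infinity so slowly that, for large $\lambda$ and $s=s_\infty(\lambda)$,
$$\lambda\ge\lambda_0(s,s,1/s),\qquad s\le s_\infty(\log\lambda)+1 .$$
The second condition gives $\E\|f\|_{C^{s-2n}}^2\le C_s(\log\lambda)^{2s+n}$. By Markov's inequality along dyadic $\lambda$, and after slowing $s_\infty$ further, almost surely $\|g\|_{C^{s-2n}}\le\lambda^{\beta'}$ for all large $\lambda$. We now apply Proposition \ref{onefreq} with $m=s=s_\infty(\lambda)$ and $\epsilon=1/s$, and conclude as before. \qed

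\begin{rem}
Let $g_0$ be one of the arithmetic hyperbolic three-manifolds of \cite{RS}, whose eigenfunctions grow polynomially along a sequence. Theorem \ref{main} shows that this growth is destroyed by smooth conformal deformations which are arbitrarily small. We do not know whether the same is true along a finite-dimensional family of deformations, such as those of \cite{ET}. Our argument needs the number of parameters to grow with the frequency.
\end{rem}

\begin{thebibliography}{BLNvH}
\bibitem[An]{An} N. Anantharaman, Entropy and the localization of eigenfunctions, Ann. of Math. 168 (2008).
\bibitem[BBvH]{BBvH} A. Bandeira, M. Boedihardjo and R. van Handel, Matrix concentration inequalities and free probability, arXiv:2108.06312.
\bibitem[BLNvH]{BLNvH} A. Bandeira, K. Lucca, P. Nizi\'c-Nikolac and R. van Handel, Matrix chaos inequalities and chaos of combinatorial type, arXiv:2412.18468.
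\bibitem[Be]{Be} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, Math. Z. 155 (1977).
\bibitem[Ber]{Ber} M. Berry, Regular and irregular semiclassical wavefunctions, J. Phys. A 10 (1977).
\bibitem[BGT]{BGT} N. Burq, P. G\'erard and N. Tzvetkov, Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds, Duke Math. J. 138 (2007).
\bibitem[CJT]{CJT} Y. Canzani, D. Jakobson and J. Toth, On the distribution of perturbations of propagated Schr\"odinger eigenfunctions, J. Spectr. Theory 4 (2014).
\bibitem[CEH]{CEH} G. Cipolloni, L. Erd\H os and J. Henheik, Eigenstate thermalisation at the edge for Wigner matrices, arXiv:2309.05488.
\bibitem[CES]{CES} G. Cipolloni, L. Erd\H os and D. Schr\"oder, Optimal multi-resolvent local laws for Wigner matrices, arXiv:2112.13693.
\bibitem[ET]{ET} S. Eswarathasan and J. Toth, Averaged pointwise bounds for deformations of Schr\"odinger eigenfunctions, Ann. Henri Poincar\'e 14 (2013).
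\bibitem[Ha]{Ha} M. Hastings, Random unitaries give quantum expanders, Phys. Rev. A 76 (2007).
\bibitem[Ho]{Ho} L. H\"ormander, The spectral function of an elliptic operator, Acta Math. 121 (1968).
\bibitem[IV]{IV} M. Ingremeau and M. Vogel, Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature, arXiv:2403.13739.
\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, $L^\infty$ norms of eigenfunctions of arithmetic surfaces, Ann. of Math. 141 (1995).
\bibitem[KT]{KT} E. Kim and Z. Tao, Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces, arXiv:2603.01127.
\bibitem[Li]{Li} C. Liverani, On contact Anosov flows, Ann. of Math. 159 (2004).
\bibitem[Ma]{Ma} G. Margulis, On Some Aspects of the Theory of Anosov Systems, Springer, 2004.
\bibitem[Mo]{Mo} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.
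\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, Comm. Math. Phys. 161 (1994).
\bibitem[Sa]{Sa} P. Sarnak, Arithmetic quantum chaos, Israel Math. Conf. Proc. 8 (1995).
\bibitem[SZ]{SZ} C. Sogge and S. Zelditch, Riemannian manifolds with maximal eigenfunction growth, Duke Math. J. 114 (2002).
\bibitem[Tr]{Tr} J. Tropp, Second-order matrix concentration inequalities, arXiv:1504.05919.
\bibitem[vSW]{vSW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. 24 (2019).
\bibitem[Zh]{Zh} M. Zhandry, How to record quantum queries, and applications to quantum indifferentiability, CRYPTO 2019.
\bibitem[Zw]{Zw} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
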